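\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Hypothesis}
\newtheorem*{main*}{Main results}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lm}{\overline{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
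\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Spectral rigidity and quantum ergodicity on quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quantum graph with Kirchhoff conditions and rationally independent lengths cannot have a spectrum more rigid than that of the Gaussian Orthogonal Ensemble. Its number variance, averaged over windows of at most $R$ mean spacings, is at least $(2/\pi^2-o(1))\log R$. The bound is uniform in the graph, and holds for $R$ up to the ratio of the total length to the longest edge. Moreover, the excess over this value dominates the quantum variance of the eigenfunctions. It follows that GOE eigenvalue statistics imply quantum ergodicity. Once the vertices of degree two are erased, nothing is assumed on the degrees, the girth, the expansion or the local limit of the graphs.
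\end{abstract}

\maketitle

\section{Introduction}

Since the work of Dyson and Mehta \cite{DM}, the rigidity of a spectrum has been measured by the \emph{number variance} $\Sigma^2(R)$, the variance of the number of levels in a window which contains $R$ levels on average. Independent levels give $\Sigma^2(R)=R$, while the Gaussian Orthogonal Ensemble (GOE) gives
\begin{equation}\label{e:DM}
\Sigma^2_{\mathrm{GOE}}(R)=\frac{2}{\pi^2}\log R+O(1).
\end{equation}
Bohigas, Giannoni and Schmit \cite{BGS} conjectured that chaotic systems with time-reversal symmetry have GOE statistics. Berry \cite{Berry} accounted for \eqref{e:DM} by writing $\Sigma^2$ as a sum over pairs of periodic orbits, keeping the diagonal pairs, and applying the sum rule of \cite{HOA}. The discarded terms have no definite sign, so this \emph{diagonal approximation} is a priori neither an upper nor a lower bound.

Kottos and Smilansky \cite{KS} proposed quantum graphs as a testing ground for the conjecture. One takes rationally independent lengths, averages over the spectrum, and then lets the graph grow. The GOE is expected for well-connected graphs \cite{Tanner}, on the basis of periodic orbit expansions \cite{BSW} and supersymmetric computations \cite{GA}; see the survey \cite{BG}. It does not appear for all graphs, as the stars show \cite{BK}. On the rigorous side, Maltsev and Osman \cite{MO} obtained the random matrix variance for two random ensembles of quantum graphs with $|E|$ edges, in smooth windows containing many more than $|E|^{2/3}$ levels. Bulk universality is now known for discrete random regular graphs \cite{HHW,OAI}.

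Eigenfunctions have been studied in parallel. Their equidistribution, or \emph{quantum ergodicity}, fails on stars \cite{BKW}, is predicted for well-connected graphs \cite{GKP}, and has been proved in several settings for expanders with few short cycles \cite{BW,AISW2}. The natural framework for \cite{AISW2} is the Benjamini-Schramm convergence of Anantharaman, Ingremeau, Sabri and Winn \cite{AISW}, who showed that the local limit determines the density of eigenvalues in fixed intervals. The number variance is out of reach of such local arguments, since it involves orbits as long as the whole graph.

\medskip

We show here that one half of \eqref{e:DM} holds for every individual graph, and that the other half forces the eigenfunctions to equidistribute. Precise statements, for a larger class of vertex conditions, are in Section~\ref{sec:results}.

\begin{main*}
Consider finite Kirchhoff quantum graphs with rationally independent lengths and no vertex of degree two. Let $\cL$ be the total length, $\Lm$ the largest length, and $\overline{\Sigma}{}^2(R)=\frac1R\int_0^R\Sigma^2$.
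\begin{enumerate}[\rm 1.]
\item As $R\to\infty$, uniformly over all such graphs with $\cL/\Lm\ge R$,
\[
\overline{\Sigma}{}^2(R)\ge\Big(\frac2{\pi^2}-o(1)\Big)\log R .
\]
\item Let $a_1,\dots,a_J$ be bounded orthonormal observables, and let $\cV(a)$ be the mean of $\langle\psi_j,a\psi_j\rangle^2$ over the eigenfunctions. Then the constant $\frac2{\pi^2}$ may be replaced by $\frac{2}{\pi^2}\sum_i\cV(a_i)$.
\item Any sequence of such graphs with $\cL/\Lm\to\infty$ and GOE local statistics is quantum ergodic.
\end{enumerate}
\end{main*}

We do not prove the matching upper bound for any family, so these results do not settle the Bohigas-Giannoni-Schmit conjecture. They show that the GOE is extremal among the possible limits, and that on quantum graphs the conjecture on eigenvalues contains the one on equidistribution.

The proof does not enumerate periodic orbits. Following \cite{BaGa}, we replace the spectral average by an average over independent edge phases. The logarithm of the secular function is analytic in these phases, and its variance dominates sums of squares of finite differences. A difference of order $p$ is essentially a sum of loops of the Green's matrix through $p$ edges. We sample these edges according to the local density of states and pass to a limit, in which the loops become the return probabilities of a Markov operator on matrix-valued functions. Each invariant function of this operator contributes $\frac2{\pi^2}\log R$, and each observable which fails to equidistribute produces an invariant function. The main difficulty is to show that no flux is lost in the limit. Here we use that the vertices reflect waves.

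That the form factor is governed by a return probability, and that its slope counts ergodic components, is a familiar heuristic \cite{AIS,CLS,WS}. Level statistics are related in \cite{VG} to a notion of ergodicity, which however does not concern the position of the eigenfunctions. Exact averaging by analyticity goes back to Lloyd \cite{Lloyd}, and Lemma~\ref{lem:diff} is an iterated form of the Douglas formula for the Dirichlet integral.

Sections~\ref{sec:QG} and~\ref{sec:results} contain the definitions and statements. Section~\ref{sec:torus} reduces the main theorem to Proposition~\ref{prop:main}. The flux is controlled in Section~\ref{sec:spread}, the Markov operator is built in Section~\ref{sec:markov}, and the proof is completed in Section~\ref{sec:end}. Examples follow in Section~\ref{sec:exam}, and elementary facts on the Green's matrix are collected in the appendix.

\section{Quantum graphs}\label{sec:QG}

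\subsection{The Laplacian on a quantum graph}
Let $(V,E)$ be a finite graph, with loops and multiple edges allowed, and with lengths $L_e>0$. Put $\cL=\sum_eL_e$ and $\Lm=\max_eL_e$. Each edge gives two oriented bonds $b,\hat b$. For each vertex $v$, let $\sigma^v$ be a real symmetric orthogonal matrix indexed by the bonds with origin $v$. The operator of the quantum graph $\cQ=(V,E,L,\sigma)$ is $-\dd^2/\dd x^2$ with the conditions
\[
(\id-\sigma^v)\Psi(v)=0,\qquad(\id+\sigma^v)\Psi'(v)=0,
\]
where $\Psi(v)$ and $\Psi'(v)$ list the boundary values and outgoing derivatives at $v$. In the terminology of \cite{AISW}, these are the real vertex conditions without Robin part. We fix $c_0>0$ and assume the following throughout.

\begin{hyp}\label{hyp}
The lengths are rationally independent, and $|\sigma^v_{bb}|\ge c_0$ for all $v$ and $b$.
\end{hyp}

\subsection{Kirchhoff conditions}
At a Kirchhoff vertex of degree $d$ we have $\sigma^v_{bb'}=\frac2d-\delta_{bb'}$, so $|\sigma^v_{bb}|\ge\frac13$ unless $d=2$. Erasing a vertex of degree two affects neither the operator nor rational independence. Thus $c_0=\frac13$ covers every Kirchhoff graph with rationally independent lengths and no circle among its components, provided $\Lm$ is measured after erasing these vertices. Dirichlet vertices are allowed as well.

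\section{Spectral rigidity of quantum graphs}\label{sec:results}

\subsection{Number variance and quantum variance}
Let $k_1^2\le k_2^2\le\dots$ be the positive eigenvalues, with any choice of orthonormal eigenfunctions $\psi_j$. The counting function $\mathfrak N(k)=\#\{j:k_j\le k\}$ equals $\cL k/\pi+O(1)$. The \emph{local statistics} of $\cQ$ is the limiting law of the point process $\{\cL(k_j-k)/\pi\}_j$, where $k$ is uniform in $[0,T]$ and $T\to\infty$. Its number variance is
\[
\Sigma^2(R)=\lim_{T\to\infty}\frac1T\int_0^T\Big(\mathfrak N\big(k+\tfrac{\pi R}{\cL}\big)-\mathfrak N(k)-R\Big)^2\dd k,
\qquad\text{and we put}\quad\overline{\Sigma}{}^2(R)=\frac1R\int_0^R\Sigma^2(r)\,\dd r .
\]
These limits exist by \S\ref{subsec:secular}. An \emph{observable} is a bounded real measurable function $a$ on the metric graph. Its mean and its norm $\|a\|_2$ refer to the probability measure $\dd x/\cL$. We set
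\[
\cV(a)=\limsup_{n\to\infty}\frac1n\sum_{j\le n}\langle\psi_j,a\psi_j\rangle^2 .
\]
Then $\cV(1)=1$, and $\cV(a)\le\|a\|_2^2$ by Lemma~\ref{lem:QV}. If $a$ has mean zero, $\cV(a)$ is its \emph{quantum variance}. A sequence $(\cQ_N)$ is \emph{quantum ergodic} if $\cV(a_N)\to0$ for all uniformly bounded observables $a_N$ of mean zero.

\subsection{The inequality and its consequences}

\begin{theorem}\label{th:main}
Let $J\in\N$ and $C_0,\varepsilon>0$. There exists $R_0=R_0(c_0,J,C_0,\varepsilon)$ with the following property. If $\cQ$ satisfies Hypothesis~\ref{hyp}, if $a_1,\dots,a_J$ are orthonormal observables bounded by $C_0$, and if $R_0\le R\le\cL/\Lm$, then
\begin{equation}\label{e:main}
\overline{\Sigma}{}^2(R)\ge\frac2{\pi^2}\Big(\sum_{i=1}^J\cV(a_i)-\varepsilon\Big)\log R .
\end{equation}
Moreover, the variance over $k$ of the Weyl remainder $\mathfrak N(k)-\cL k/\pi$ is at least half of the right-hand side.
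\end{theorem}

The choice $J=1$, $a_1=1$ gives the first of the main results.

\begin{corollary}\label{cor:QE}
Let $\cQ_N$ satisfy Hypothesis~\ref{hyp}, with $\cL/\Lm\to\infty$. Suppose that the local statistics of $\cQ_N$ converge in law to a point process whose number variance is at most $(\frac{2D}{\pi^2}+o(1))\log R$ as $R\to\infty$. Then $D\ge1$, and for uniformly bounded observables $a_N$ of mean zero,
\[
\cV(a_N)\le(D-1)\|a_N\|_2^2+o(1).
\]
In particular, the limit cannot be the GUE process, the GSE process or a lattice. If it is the GOE process, then $(\cQ_N)$ is quantum ergodic.
\end{corollary}

\begin{proof}
By the moment bounds of Lemma~\ref{lem:moments}, $\overline{\Sigma}{}^2(R)$ converges, for each $R$, to the corresponding quantity for the limit process. Apply \eqref{e:main} with $a_1=1$, and let $N\to\infty$, then $R\to\infty$, then $\varepsilon\to0$. This gives $D\ge1$. Along a subsequence on which $\|a_N\|_2$ is bounded below, do the same with $a_1=1$ and $a_2=a_N/\|a_N\|_2$. Along a subsequence on which $\|a_N\|_2\to0$, use $\cV(a_N)\le\|a_N\|_2^2$.
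\end{proof}

\section{The evolution operator on the torus of phases}\label{sec:torus}

By scaling, we assume from now on that $\cL=1$. Matrices indexed by bonds are split into $2\times2$ blocks indexed by edges. A function on $E$, such as $L$, is identified with a diagonal matrix. We write $|\cdot|$ for the Hilbert-Schmidt norm, $\top$ for the transpose, and $a_e$ for the mean of an observable $a$ over the edge $e$.

\subsection{The secular function}\label{subsec:secular}
Let $S=\bigoplus_v\sigma^v$. Let $Y$ be block diagonal with blocks $\frac12\left(\begin{smallmatrix}1+\ii&1-\ii\\1-\ii&1+\ii\end{smallmatrix}\right)$, so that $Y$ is symmetric and unitary, and $Y^2$ reverses the bonds. For $\zeta\in\C^E$, define
\[
U(\zeta)=Y\ee^{\ii\zeta/2}S\,\ee^{\ii\zeta/2}Y .
\]
This matrix is symmetric. It is unitary for real $\zeta$, and a strict contraction when all $\Im\zeta_e>0$. The eigenspace of $k^2>0$ is isomorphic to $\ker(\id-U(kL))$; we recall this in the appendix. When all $\Im\zeta_e>0$, put
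\[
F(\zeta)=\log\det(\id-U(\zeta))=\sum_{n\in\N^E\setminus\{0\}}c_n\ee^{\ii n\cdot\zeta},
\qquad M(\zeta)=\ii\,\frac{\id+U(\zeta)}{\id-U(\zeta)} .
\]
We call $M$ the \emph{Green's matrix}. It is symmetric, and $\Im M>0$. Adding $2\pi$ to $\zeta_e$ conjugates $U$ and $M$ by a sign on the block $e$. Let $\theta$ be uniform on $(\R/4\pi\mathbb Z)^E$, with expectation $\E_\theta$. Finally, put
\[
\ell_n=n\cdot L,\qquad\mu=\sum_n|c_n|^2\delta_{\ell_n}.
\]

Outside the closed null set where $\det(\id-U(\theta))=0$, the bounded function $\Im F$ has the continuous boundary value $\frac12\sum(\alpha-\pi)$, where $\alpha\in(0,2\pi)$ runs over the eigenphases of $U(\theta)$. The eigenphases of $U(\theta+kL)$ increase with $k$, at total speed $2$. So for almost every $\theta$, the number of zeros of $k\mapsto\det(\id-U(\theta+kL))$ in $(0,\pi R]$ is
\begin{equation}\label{e:count}
\mathfrak n(\theta)=R-\tfrac1\pi\big(\Im F(\theta+\pi RL)-\Im F(\theta)\big).
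\end{equation}
By rational independence, $kL$ equidistributes on the torus, and spectral averages become averages over $\theta$. Parseval's identity then gives
\begin{equation}\label{e:parseval}
\Sigma^2(R)=\frac1{\pi^2}\int(1-\cos\pi R\ell)\,\dd\mu(\ell),\qquad
\overline{\Sigma}{}^2(R)=\frac1{\pi^2}\int\Big(1-\frac{\sin\pi R\ell}{\pi R\ell}\Big)\dd\mu(\ell).
\end{equation}
In the same way, the variance of the Weyl remainder is $\mu(\R)/2\pi^2$.

\subsection{Reduction to a moment bound}
For $\eta>0$ and $p\ge2$, let
\[
I_p(\eta)=\frac1{(p-1)!}\int(2\eta\ell)^p\,\ee^{-2\eta\ell}\,\dd\mu(\ell).
\]

\begin{proposition}\label{prop:main}
Let $\cQ_N$ satisfy Hypothesis~\ref{hyp}. Let $a_1,\dots,a_J$ be orthonormal observables on $\cQ_N$, bounded by $C_0$, with $\cV(a_i)\to v_i$. Let $\eta=\eta_N$ be random variables such that $\eta\to\infty$ and $\eta\Lm\to0$ uniformly. Suppose that, for some $D<\infty$,
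\begin{equation}\label{e:hypI}
\limsup_{N\to\infty}\E\,I_p(\eta)\le2D\qquad\text{for every }p\ge2 .
\end{equation}
Then $\sum_iv_i\le D$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main} from Proposition~\ref{prop:main}]
Put $G(R)=\int\min(1,R^2\ell^2)\,\dd\mu$. We claim that, for $R_0$ large enough,
\begin{equation}\label{e:G}
G(R)\ge2\Big(\sum_i\cV(a_i)-\varepsilon\Big)\log R .
\end{equation}
Otherwise there is a sequence of counterexamples with $R\to\infty$ and $\cV(a_i)\to v_i$. Choose $\eta$ with density proportional to $1/\eta$ on $[\log R,R/\log R]$. A Gamma variable of shape $p\ge2$ dominates one of shape $2$, so
\[
\int_0^yI_p(\eta)\frac{\dd\eta}{\eta}\le\int\min(1,2y^2\ell^2)\,\dd\mu(\ell).
\]
Hence $\E I_p\le(1+o(1))G(R)/\log R$, and \eqref{e:hypI} holds with $D=\sum v_i-\varepsilon$. This contradicts the proposition.

For each $\varepsilon'>0$ there is $\delta\in(0,1)$ such that $1-\frac{\sin\pi x}{\pi x}\ge(1-\varepsilon')\min(1,\delta^2x^2)$ for all $x>0$. So $\pi^2\overline{\Sigma}{}^2(R)\ge(1-\varepsilon')G(\delta R)$, and \eqref{e:main} follows from \eqref{e:G} after adjusting $\varepsilon$ and $R_0$. The last assertion follows from $\mu(\R)\ge G(R)$.
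\end{proof}

Until the end of Section~\ref{sec:end}, we work under the assumptions of Proposition~\ref{prop:main} and drop the index $N$. The expectation $\E$ includes the independent variables $\eta$ and $\theta$. Unless stated otherwise, $F$ and $M$ are evaluated at $\theta+\ii\eta L$.

\subsection{Changing a few phases}
For $s\in\R$, let $\varphi\in(0,2\pi)$ be given by $s=-\cot(\varphi/2)$. The \emph{jump} $(e,s)$ adds $\varphi$ to $\theta_e$, and $\Delta_{e,s}\Phi$ denotes the resulting increment of a function $\Phi(\theta)$. If $\Phi=\sum\widehat\Phi_n\ee^{\ii n\cdot\theta}$ is smooth, scalar or matrix-valued, with frequencies in $(\frac12\N)^E$, we put
\[
\|\Phi\|_{(p)}^2=\sum_n(2\eta\ell_n)^p|\widehat\Phi_n|^2 .
\]
In particular $\|F\|_{(p)}^2=(p-1)!\,I_p(\eta)$.

\begin{lemma}\label{lem:diff}
With the sum running over distinct edges in whose phases $\Phi$ is $2\pi$-periodic,
\[
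\sum_{e_1,\dots,e_p}\ \prod_{i=1}^p\frac{\eta L_{e_i}}{2\pi}\int_{\R^p}\E_\theta\big|\Delta_{e_1,s_1}\cdots\Delta_{e_p,s_p}\Phi\big|^2\,\dd s\le\|\Phi\|_{(p)}^2 .
\]
\end{lemma}

\begin{proof}
For $m\in\N$, the integral of the Fej\'er kernel gives $\int_\R|\ee^{\ii m\varphi}-1|^2\dd s=4\pi m$. By Parseval's identity, the left side is $\sum_n|\widehat\Phi_n|^2\sum_{e_1,\dots,e_p}\prod_i2\eta n_{e_i}L_{e_i}$. Since all $n_e\ge0$, the inner sum is at most $(2\eta\ell_n)^p$.
\end{proof}

\begin{lemma}\label{lem:jump}
Perform jumps $(e,s_e)$ on the edges of a set $I$, and let $F',M'$ be the new values of $F,M$. There is a nonvanishing function $c$ such that
\[
\ee^{F'-F}=\det(s+M_{II})\prod_{e\in I}c(s_e),\qquad
M'_{ee'}=M_{ee'}-M_{eI}(s+M_{II})^{-1}M_{Ie'}\quad(e,e'\notin I).
\]
\end{lemma}

\begin{proof}
We have $U'=\Gamma U\Gamma$, where $\Gamma=\ee^{\ii\varphi/2}$ on $I$ and $\Gamma=1$ elsewhere. Thus $U'=\Gamma^{-1}(\Gamma^2U)\Gamma$. Since $2U(\id-U)^{-1}=-\id-\ii M$, the matrix $X=(\id-\Gamma^2U)(\id-U)^{-1}$ has the rows of $\id$ outside $I$, and the rows of $-\Gamma\sin(\varphi/2)(s+M)$ on $I$. Its determinant gives the first formula. The second follows from $(\id-\Gamma^2U)^{-1}=(\id-U)^{-1}X^{-1}$ and $2\ii(\id-U)^{-1}=M+\ii$.
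\end{proof}

\section{Spreading of the Green's matrix}\label{sec:spread}

We use the following normalization:
\[
r_e=\tr\Im M_{ee},\qquad\rho_e=\frac{\Im M_{ee}}{r_e},\qquad\nu_e=\frac{L_er_e}2,\qquad\gamma_{ee'}=\frac{\sqrt\eta\,M_{ee'}}{\sqrt{r_er_{e'}}}.
\]
Here $\nu_e$ is the smoothed local density of states, and $\E\sum\nu_e=1$. The conservation of flux, Lemma~\ref{lem:ward}(i), reads
\begin{equation}\label{e:ward}
\frac{\eta L_e}{2r_e}\id+\sum_{e'}\nu_{e'}\gamma_{ee'}\gamma_{ee'}^*=(1+o(1))\,\rho_e
\end{equation}
as quadratic forms, with a uniform $o(1)$. By Lemma~\ref{lem:ward}(ii), $\nu_e-L_e=-L_e\Im\partial_eF$. By Parseval's identity, both $\E_\theta\sum_e(\nu_e-L_e)^2$ and $\E_\theta(\sum_eu_e(\nu_e-L_e))^2$ are then at most $I_2/4\eta^2$, for any deterministic $u_e\in[-1,1]$. Since $\sum L_e^2\le\Lm$, we obtain
\begin{equation}\label{e:conc}
\E\Big[\eta\sum_e\nu_e^2\Big]\to0,\qquad\E\Big(\sum_eu_e(\nu_e-L_e)\Big)^2\to0 .
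\end{equation}
This section shows that the flux in \eqref{e:ward} does not concentrate on a few pairs of edges.

\begin{proposition}\label{prop:UI}
We have $\displaystyle\lim_{T\to\infty}\limsup_{N\to\infty}\ \E\sum_{e,e'}\nu_e\nu_{e'}|\gamma_{ee'}|^2\,\mathbf 1_{|\gamma_{ee'}|>T}=0$.
\end{proposition}

\subsection{One edge}
Let $K\ge1$, and let $m_1,m_2$ be the eigenvalues of $M_{ee}$. We call $e$ \emph{$K$-regular} if $|m_1|,|m_2|\le Kr_e$ and $|m_1-m_2|\ge r_e/K$. The next lemma is the only place where $c_0$ is used.

\begin{lemma}\label{lem:regular}
There is $\delta(K)$, depending only on $K$ and $c_0$ and tending to $0$ as $K\to\infty$, such that $\E\sum_{e\text{ not $K$-regular}}\nu_e\le\delta(K)$ for large $N$.
\end{lemma}

\begin{proof}
Fix $e=\{b,\hat b\}$ and $\eta\le1/\Lm$. By the Schur complement formula,
\[
\big((\id-U)^{-1}\big)_{ee}=\big(\id-\ee^{\ii\zeta_e}Y_{ee}\,\Xi\,Y_{ee}\big)^{-1},
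\]
where $\Xi$ is a symmetric $2\times2$ matrix which depends analytically on the variables $\ee^{\ii\zeta_{e'}/2}$, $e'\ne e$, and equals $S_{ee}$ when they vanish. It is a contraction, since $\Im M_{ee}>0$ for all $\Im\zeta_e>0$. With $z=\ee^{\ii\theta_e}$, we get
\[
m_j=\ii\,\frac{1+z\omega_j}{1-z\omega_j},\qquad\omega_{1,2}=\ee^{-\eta L_e}\Big(\Xi_{b\hat b}\pm\sqrt{\Xi_{bb}\Xi_{\hat b\hat b}}\Big).
\]
Thus $r_e=\Im m_1+\Im m_2$ is a sum of two Poisson kernels in $z$. Under the probability measure $\frac12r_e\,\dd\theta$, the other phases are uniform, an index $j\in\{1,2\}$ is chosen uniformly, and $z$ has density $\Im m_j$. We must show that $e$ is regular with high probability under this measure.

By subharmonicity, $\E_\theta\log|\Xi_{bb}|\ge\log|S_{bb}|\ge\log c_0$. As $|\Xi_{bb}|\le1$, the event $|\Xi_{bb}|<x$ has probability at most $\log c_0/\log x$ for $x<1$. The same holds for $\hat b$. So $|\omega_1-\omega_2|$ is bounded below in probability, and so is $|m_1-m_2|/r_e$, because
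\[
|m_1-m_2|=\frac{2|\omega_1-\omega_2|}{|1-z\omega_1|\,|1-z\omega_2|}\ge\tfrac12|\omega_1-\omega_2|\max_l|m_l|\ge\tfrac14|\omega_1-\omega_2|\,r_e .
\]

Next fix $j$, put $d=1-|\omega_j|$, and let $Q>1$. For $|\omega|\le1$, the set $\{z:|1-z\omega|\le x\}$ has normalized Lebesgue measure at most $x$. The density of $z$ is at most $\min(2/d,\,2d/|1-z\omega_j|^2)$. Hence, outside an event of probability $8/Q$, we have $|1-z\omega_l|\ge d/Q$ for $l=1,2$, and $|1-z\omega_j|\le Qd$. In that case $|m_l|\le2Q/d$ and $r_e\ge\Im m_j\ge1/(Q^2d)$, so that $|m_l|\le2Q^3r_e$.
\end{proof}

\subsection{Two edges}
Let $\cK$ be the set of complex symmetric $2\times2$ matrices $A$ with $\Im A\ge0$, whose eigenvalues $\alpha_1,\alpha_2$ satisfy $|\alpha_j|\le2K$ and $|\alpha_1-\alpha_2|\ge1/2K$. In a unitary triangular form of $A$, the off-diagonal entry has modulus at most $2\sqrt{\Im\alpha_1\Im\alpha_2}$. So $|A|\le5K$, and $\cK$ is compact.

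\begin{lemma}\label{lem:two}
For $A,A'\in\cK$ and a $2\times2$ matrix $B$, let
\[
d(x,x')=\det\big(\id-(x+A)^{-1}B(x'+A')^{-1}B^\top\big),\qquad\mathcal I=\iint_{\R^2}\min(1,|d-1|^2)\,\dd x\,\dd x'.
\]
There are $\beta\in(0,1)$ and $c>0$, depending only on $K$, such that:
\begin{enumerate}[\rm(i)]
\item if $|B|\le\beta$, then $\mathcal I\ge c|B|^4$;
\item if $|B|\ge2$ and the entrywise imaginary part of $B$ has norm at most $1$, then $\mathcal I\ge c|B|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $d=1-\tr X+\det X$, where $X=(x+A)^{-1}B(x'+A')^{-1}B^\top$.

(i) A symmetric matrix with distinct eigenvalues has eigenvectors $u_j$ with $u_j^\top u_l=\delta_{jl}$. Therefore
\[
\tr X=\sum_{j,l}\frac{(u_j^\top Bu'_l)^2}{(x+\alpha_j)(x'+\alpha'_l)},
\]
which vanishes identically only if $B=0$. By homogeneity and compactness, its $L^2$ norm on $[10K,11K]^2$ is at least $c|B|^2$. On this square $\det X=O(|B|^4)$, and the claim follows for small $\beta$.

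(ii) The assumptions give $\Re\tr BB^\top\ge|B|^2-2\ge|B|^2/2$. For $x,x'\in[C|B|,2C|B|]$, we have $xx'\tr X=\tr BB^\top+O(K|B|^2/C)$ and $\det X=O(C^{-4})$. If $C=C(K)$ is large, then $|d-1|\ge1/(16C^2)$ on this square, whose area is $C^2|B|^2$.
\end{proof}

For intermediate $|B|$, the function $d$ can be identically $1$. To get around this, we increase the absorption $\eta$ until $B$ becomes small.

\subsection{Proof of Proposition~\ref{prop:UI}}
Fix $K,Q>1$. For $y\in[\eta,Q\eta]$, let $F^y,M^y$ be the values at $\theta+\ii yL$. Write $F^y-F=\int_\eta^y\partial_{y'}F^{y'}\dd y'$, and note that $\|\partial_yF^y\|_{(p)}\le\|F\|_{(p+2)}/2\eta$. The Cauchy-Schwarz inequality, Lemma~\ref{lem:diff} and \eqref{e:hypI} give
\begin{align}
\E\sum_e\eta L_e\,\sup_y\int|\Delta_{e,s}(F^y-F)|^2\,\dd s&\le C_Q,\label{e:one}\\
\E\sum_{e\ne e'}\eta^2L_eL_{e'}\,\mathfrak D_{ee'}&\le C_Q,\qquad\mathfrak D_{ee'}:=\sup_y\iint|\Delta_{e,s}\Delta_{e',s'}F^y|^2\,\dd s\,\dd s'.\label{e:twoD}
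\end{align}

Call $e$ \emph{good} if it is $K$-regular and the supremum in \eqref{e:one} is at most $r_e/\sqrt\eta$. By Lemma~\ref{lem:regular} and \eqref{e:one}, the other edges have expected $\nu$-mass at most $\delta(K)+o(1)$. Put $A^y=M^y_{ee}/r_e$ and $s=r_ex$, where $r_e$ is still evaluated at $\eta$. By Lemma~\ref{lem:jump},
\[
\exp\Delta_{e,s}(F^y-F)=\det(x+A^y)/\det(x+A^\eta).
\]
For good edges, this ratio of monic quadratic polynomials tends to $1$ in measure, uniformly, and the roots of the denominator are bounded. So the eigenvalues of $A^y$ are within $o(1)$ of those of $A^\eta$. Thus, for large $N$, we have $A^y\in\cK$ for all good $e$ and all $y\in[\eta,Q\eta]$.

Let $\mathfrak m_{ee'}=\nu_e\nu_{e'}|\gamma_{ee'}|^2=\frac\eta4L_eL_{e'}|M_{ee'}|^2$ and $B^y=M^y_{ee'}/\sqrt{r_er_{e'}}$. We bound the expected $\mathfrak m$-mass of four classes of pairs.

\emph{(a) One of the edges is not good.} By \eqref{e:ward}, $\sum_{e'}\mathfrak m_{ee'}\le(1+o(1))\nu_e$. So the mass is at most $2\delta(K)+o(1)$.

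\emph{(b) $e=e'$ is good.} Then $\mathfrak m_{ee}\le25K^2\eta\nu_e^2$, and the mass is $o(1)$ by \eqref{e:conc}.

\emph{(c) $e\ne e'$ are good, $|B^\eta|\le2$ and $|B^{Q\eta}|\ge\beta$.} Then $|M_{ee'}|\le\frac2\beta|M^{Q\eta}_{ee'}|$. By Lemma~\ref{lem:ward} at absorption $Q\eta$, the mass is at most $4/(\beta^2Q)+o(1)$.

\emph{(d) All other pairs.} Lemma~\ref{lem:jump} shows that $\exp\Delta_{e,s}\Delta_{e',s'}F^y$ is the function $d$ of Lemma~\ref{lem:two}, for the matrix $B^y$, at $(s/r_e,s'/r_{e'})$. Also $|w|\ge\frac12\min(1,|\ee^w-1|)$ for $w\in\C$. We deduce that
\[
\mathfrak D_{ee'}\ge c_K\,r_er_{e'}\min(|B^\eta|^4,|B^\eta|^2).
\]
Indeed, if $|B^\eta|\le\beta$, use (i) at $y=\eta$. If $|B^\eta|>2$, use (ii) at $y=\eta$; its assumption holds because $\Im M\ge0$. In the remaining case, $\beta<|B^\eta|\le2$ and $|B^{Q\eta}|<\beta$, and we use (i) at a value of $y$ where $|B^y|=\beta$.

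Since $|\gamma_{ee'}|^2=\eta|B^\eta|^2$, a pair of class (d) with $|\gamma_{ee'}|>T$ satisfies
\[
\mathfrak m_{ee'}\le C_K\,\eta^2L_eL_{e'}\mathfrak D_{ee'}/\min(T^2,\eta).
\]
By \eqref{e:twoD}, the limit superior in the proposition is therefore at most $2\delta(K)+4/(\beta^2Q)+C_{K,Q}/T^2$. Recall that $\beta$ depends only on $K$. Let $T\to\infty$, then $Q\to\infty$, then $K\to\infty$.\qed

\section{Construction of a limiting Markov operator}\label{sec:markov}

\subsection{Sampling the jumps}
By \eqref{e:conc}, we have $Z:=\sum\nu_e=1+o(1)$ on an event of probability $1-o(1)$. We condition on this event, which multiplies expectations of nonnegative variables by at most $1+o(1)$.

For a jump $(e,s)$, put
\[
t=(s+M_{ee})^{-1},\qquad w=\big|r_e\,\rho_e^{1/2}t\rho_e^{1/2}\big|^2,\qquad\kappa=\frac{r_et}{\sqrt w},\qquad\mathsf k=\rho_e^{1/2}\kappa\rho_e^{1/2}.
\]
The matrix $r_e\rho_e^{1/2}t\rho_e^{1/2}$ has the form $(H+\ii)^{-1}$ with $H$ real symmetric. So $w\le2$, and $\mathsf k$ is symmetric and normal, with $|\mathsf k|=1$. Moreover $r_et\rho_et^*=r_et^*\rho_et=-\Im t$. Since $-t$ is a Herglotz function of $s$, equivalent to $-1/s$ at infinity, we have $-\int\Im t\,\dd s=\pi\id$. Hence $w\,\dd s/(\pi r_e)$ is a probability measure. Denoting its expectation by $\E_s$, we have
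\begin{equation}\label{e:kappa}
\E_s[\kappa\rho_e\kappa^*]=\E_s[\kappa^*\rho_e\kappa]=\id .
\end{equation}

Given $(\eta,\theta)$, choose independent jumps $(e_i,s_i)$, $i\ge0$, with law
\begin{equation}\label{e:law}
\frac{\nu_e}Z\cdot\frac{w\,\dd s}{\pi r_e}=\frac{w}{\eta Z}\cdot\frac{\eta L_e}{2\pi}\,\dd s .
\end{equation}
Write $\rho_i,\kappa_i,w_i,\gamma_{ij}$ for the associated quantities. By \eqref{e:conc}, any fixed number of the $e_i$ are distinct with probability tending to $1$.

These variables are tight. For $\gamma_{12}$ this follows from \eqref{e:ward}. If $e$ is $K$-regular and $\alpha_j=m_j/r_e$, then $|r_et|\le C_K/\min_j|x+\alpha_j|$ for $s=r_ex$. So the probability that $|\kappa|>T$ is at most $\int\min(2,|r_et|^2/T^2)\,\dd x\le C_K'/T$. Together with Lemma~\ref{lem:regular}, this shows that $\kappa_1$ is tight.

Along a subsequence, the array formed by the $\rho_i$, the $\kappa_i$, the values $(a_l)_{e_i}$ and the $\gamma_{ij}$, $i\ne j$, converges in law to an exchangeable array. We apply the Aldous-Hoover theorem \cite[Theorem 7.22]{Kal}: an exchangeable array $(X_{ij})_{i\neq j}$ in a Polish space has the law of $f(\xi,x_i,x_j,u_{\{i,j\}})$, where $f$ is measurable and all the arguments are independent and uniform on $[0,1]$. For fixed $\xi$, the limit is thus described by functions
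\[
\rho(x),\quad\kappa(x),\quad a_l(x),\quad\gamma(x,y,u)=\gamma(y,x,u)^\top .
\]
We may also assume that $\sum_eL_e(a_l)_e(a_{l'})_e$ converges to some $\mathsf G_{ll'}$. Averaging over edges is an orthogonal projection, so $\mathsf G\le\id$.

\begin{lemma}\label{lem:limit}
For almost every $\xi$, we have $\int a_la_{l'}\,\dd x=\mathsf G_{ll'}$ and, almost everywhere,
\begin{gather}
\iint\gamma\gamma^*\,\dd y\,\dd u=\iint\gamma\,(\kappa\rho\kappa^*)(y)\,\gamma^*\,\dd y\,\dd u=\rho(x),\label{e:W}\\
\int\gamma(x,y,u)\,\dd u=0 .\label{e:centered}
\end{gather}
\end{lemma}

\begin{proof}
Let $H_{12}$ be $\gamma_{12}\gamma_{12}^*-\rho_1$ or $\gamma_{12}\kappa_2\rho_2\kappa_2^*\gamma_{12}^*-\rho_1$. In both cases $H_{12}$ is uniformly integrable as $N\to\infty$. In the first case this is Proposition~\ref{prop:UI}. In the second, the proposition handles the event $|\kappa_2|\le T$. On the complement, average first over $e_1$: by the complex conjugate of \eqref{e:ward} and by $|\mathsf k|=1$, the contribution is $O(\mathbb P(|\kappa_2|>T))$.

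By \eqref{e:ward} and \eqref{e:kappa}, the mean of $H_{12}$ over the second jump tends to $0$ in $L^1$; note that $\sum_e\nu_e\eta L_e/r_e\le\eta\Lm$. The $H_{1j}$ are conditionally independent. By truncation, it follows that
\[
\lim_{m\to\infty}\limsup_{N\to\infty}\E\Big|\frac1m\sum_{j=2}^{m+1}H_{1j}\Big|=0 .
\]
By Fatou's lemma, these averages tend to $0$ in $L^1$ for the limit array too, and the law of large numbers gives \eqref{e:W}. The first assertion follows in the same way from \eqref{e:conc}.

For \eqref{e:centered}, put $\tilde\gamma=\gamma\min(1,T/|\gamma|)$. For fixed $(\eta,\theta)$, the kernel $\gamma_{ee'}$ defines an operator on $L^2(\nu/Z;\C^2)$ which is unitarily equivalent to $\frac{\sqrt\eta}{2Z}L^{1/2}ML^{1/2}$. Its norm is $O(\eta^{-1/2})$ by Lemma~\ref{lem:ward}. So the operator with kernel $\tilde\gamma$ has norm at most $o(1)+\|\gamma-\tilde\gamma\|_{L^2}$, and Hilbert-Schmidt norm at most $2$. The mean fourth power of its Schatten $4$-norm thus satisfies
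\[
\E\tr(\tilde\gamma_{12}\tilde\gamma_{32}^*\tilde\gamma_{34}\tilde\gamma_{14}^*)\le o(1)+8\,\E|\gamma_{12}-\tilde\gamma_{12}|^2 .
\]
The trace is a bounded continuous function of the array. In the limit, its mean is the mean fourth power of the Schatten $4$-norm of the kernel $\int\tilde\gamma\,\dd u$. Let $T\to\infty$ and use Proposition~\ref{prop:UI}.
\end{proof}

\subsection{The operator}
Fix $\xi$. The matrix $\mathsf k(x)=\rho^{1/2}\kappa\rho^{1/2}$ is symmetric and normal, so it is diagonal in a real orthonormal basis. Define $\mathsf k^{1/2}$ using a fixed branch of the square root, and put
\[
h=(\mathsf k^*\mathsf k)^{1/2},\qquad q=\mathsf k^{1/2}\rho^{-1/2},\qquad g(x,y,u)=q(x)\,\gamma(x,y,u)\,q(y)^\top .
\]
Here $\rho^{-1/2}$ is taken to be zero on $\ker\rho$. The matrix $h$ is real symmetric, and $\tr h^2=1$. Let $\Pi$ be the projection on the range of $\rho$. Then $\gamma=\Pi(x)\gamma\Pi(y)$ by \eqref{e:W}, and
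\begin{equation}\label{e:q}
q^\top q=\Pi\kappa\Pi,\qquad q^\top h\bar q=\Pi\kappa\rho\kappa^*\Pi,\qquad q^*hq=\Pi\kappa^*\rho\kappa\Pi,\qquad q\rho q^*=h .
\end{equation}

Let $\cH_0$ be the space of functions $h^{1/2}\chi h^{1/2}$ with $\chi:[0,1]\to\C^{2\times2}$ bounded, and let $\cH$ be its closure in $L^2([0,1];\C^{2\times2})$. Define
\[
(\cT\phi)(x)=\int\cT(x,y)\phi(y)\,\dd y,\qquad\cT(x,y)\chi=\int g(x,y,u)\,\chi\,g(x,y,u)^*\,\dd u .
\]
By \eqref{e:W} and \eqref{e:q}, $\cT h=h$. Since $g(y,x,u)=g(x,y,u)^\top$, the formal adjoint is $\cT^*\phi=\overline{\cT\bar\phi}$, and so $\cT^*h=h$. We also use the space $L^1$ obtained by completing $\cH_0$ for the norm $\|\phi\|_1$, the integral of the trace norm of $h^{1/2}\phi h^{1/2}$. By H\"older's inequality, $\|\phi\|_1\le\|\phi\|_\cH$.

\begin{lemma}\label{lem:ergodic}
The operator $\cT$ extends to a contraction of $\cH$. As $\lambda\uparrow1$, the means $\cA_\lambda=(1-\lambda)\sum_{j\ge0}\lambda^j\cT^{j+1}$ converge strongly on $\cH$ to the orthogonal projection $P$ on $\ker(\id-\cT)$. They also converge strongly on $L^1$.
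\end{lemma}

\begin{proof}
Both $\cT$ and $\cT^*$ preserve the inequalities $-h\le\phi\le h$. So the symmetric operator $\mathcal B=\cT^*\cT$ on $\cH_0$ has bounded orbits. Iterating the Cauchy-Schwarz inequality gives $\|\mathcal B\phi\|\le\|\phi\|^{1-2^{-n}}\|\mathcal B^{2^n}\phi\|^{2^{-n}}$, whence $\|\mathcal B\phi\|\le\|\phi\|$. Thus $\cT$ is a contraction, and the mean ergodic theorem applies. For $\phi\ge0$, we have $\|\cT\phi\|_1=\int\tr(h\,\cT\phi)=\|\phi\|_1$. Hence the powers of $\cT$ are uniformly bounded on $L^1$, and the last claim follows by density.
\end{proof}

\subsection{Loops}
Write $g_{ij}=g(x_i,x_j,u_{\{i,j\}})$. For $p\ge3$, put
\[
\mathfrak c_p=\E\big[\,|\tr g_{12}g_{23}\cdots g_{p1}|^2\,\big|\,\xi\big]\in[0,\infty].
\]
Formally, $\mathfrak c_p$ is the trace of $\cT^p$. We do not know that $\cT$ is compact, but positivity suffices for a lower bound.

\begin{lemma}\label{lem:loops}
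We have $\displaystyle\liminf_{\lambda\uparrow1}\,(1-\lambda)^2\sum_{j,j'\ge0}\lambda^{j+j'}\mathfrak c_{j+j'+4}\ge\rank P$.
\end{lemma}

\begin{proof}
Let $\cS_\lambda(x,y)$ be the kernel of $\cA_\lambda\cT$. The linear map $\chi\mapsto X\chi X^*$ has trace $|\tr X|^2$. By Tonelli's theorem, the expression in the lemma equals
\[
\iint\operatorname{Tr}\big(\cS_\lambda(x,y)\cS_\lambda(y,x)\big)\,\dd x\,\dd y ,
\]
and the integrand is nonnegative.

For a fixed matrix $\chi$, the function $\phi_y=\cT(\cdot,y)\big(h(y)^{1/2}\chi h(y)^{1/2}\big)$ is bounded in $L^1$ uniformly in $y$, since $\cT^*h=h$. By Lemma~\ref{lem:ergodic} and dominated convergence, $y\mapsto\cA_\lambda\phi_y$ converges in $L^1(\dd y;L^1)$. Hence $\cS_\lambda$ converges in measure to a kernel $\cS$, and $P\phi=\int\cS(\cdot,y)\phi(y)\,\dd y$ for $\phi\in\cH_0$. As $P$ is self-adjoint, $\cS(y,x)=\cS(x,y)^*$. By Fatou's lemma, the limit inferior is at least $\iint|\cS(x,y)|^2$. If this integral is finite, it is the squared Hilbert-Schmidt norm of $P$, which is its rank.
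\end{proof}

\section{End of proof of the main result}\label{sec:end}

\subsection{Closed paths}
We first show that
\begin{equation}\label{e:rank}
\E\rank P\le D .
\end{equation}
Fix $p\ge3$ and write $\Delta=\Delta_{e_1,s_1}\cdots\Delta_{e_p,s_p}$. By Lemma~\ref{lem:diff}, \eqref{e:law} and \eqref{e:hypI},
\begin{equation}\label{e:sampled}
\limsup_{N\to\infty}\E\Big[\mathbf 1_{e_i\text{ distinct}}\;|\Delta F|^2\prod_{i=1}^p\frac{\eta}{w_i}\Big]\le2D\,(p-1)!\,.
\end{equation}

For $I\subset\{1,\dots,p\}$, write $s+M_{II}=t^{-1}(\id+tW)$, where $t$ is block diagonal and $W$ has zero diagonal blocks. After conjugation by $\sqrt r$, the blocks of $tW$ become $\sqrt{w_i/\eta}\,\kappa_i\gamma_{ij}$, which tend to $0$ in probability. By Lemma~\ref{lem:jump}, $\Delta F$ is congruent modulo $2\pi\ii$ to
\[
\sum_{I}(-1)^{p-|I|}\log\det(\id+tW)_{II},
\]
because the terms depending on a single jump cancel. When this sum is small, its modulus is at most $|\Delta F|$.

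Expand the logarithms into closed walks. Only the walks which visit all $p$ indices survive the alternating sum. Each contains the factor $\prod_i\sqrt{w_i/\eta}$, and each step beyond the $p$-th brings a further factor $\sqrt{w_i/\eta}\le\sqrt{2/\eta}$. Therefore, in probability,
\[
|\Delta F|^2\prod_i\frac\eta{w_i}\ge\Big|\sum_{(i_1\dots i_p)}\tr\big(\kappa_{i_1}\gamma_{i_1i_2}\cdots\kappa_{i_p}\gamma_{i_pi_1}\big)\Big|^2-o(1),
\]
where the sum runs over the $(p-1)!$ cyclic orders. We pass to the limit array by Fatou's lemma. By \eqref{e:q}, each trace becomes $\tr(g_{i_1i_2}\cdots g_{i_pi_1})$.

A cyclic order and its reverse give the same trace, by transposition. Now condition on $\xi$ and the $x_i$. The $g_{ij}$, $i<j$, are then independent, square integrable, and centered by \eqref{e:centered}. If two unoriented cycles differ, one of them uses a pair $\{i,j\}$ which the other does not, so their traces are orthogonal. The mean square of the sum is thus $4\cdot\frac{(p-1)!}2\,\E\mathfrak c_p$. Comparing with \eqref{e:sampled}, we get $\E\mathfrak c_p\le D$ for all $p\ge3$. Lemma~\ref{lem:loops} and Fatou's lemma yield \eqref{e:rank}.

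\subsection{Open paths}
Let $a=a_l$ be one of the observables. We now show that
\begin{equation}\label{e:open}
\E\|P(ah)\|_\cH^2\ge v_l .
\end{equation}
For $p\ge0$, consider
\[
\mathfrak J_p=\frac1{p!}\cdot\frac\eta4\sum_{e,e'}L_eL_{e'}(a_e-a_{e'})^2\,\|M_{ee'}\|_{(p)}^2 .
\]
Since $\sum_p\lambda^p(2\eta\ell)^p\ee^{-2\eta\ell}/p!=\ee^{-2(1-\lambda)\eta\ell}$, the mean $(1-\lambda)\sum_p\lambda^p\mathfrak J_p$ is the left side of Lemma~\ref{lem:QV} at absorption $(1-\lambda)\eta$. So
\begin{equation}\label{e:upper}
\limsup_{N\to\infty}\ (1-\lambda)\sum_{p\ge0}\lambda^p\,\E\mathfrak J_p\le2\mathsf G_{ll}-2v_l .
\end{equation}

For a lower bound, apply Lemma~\ref{lem:diff} to $M_{ee'}$, with jumps on edges other than $e,e'$. Take $e=e_0$ and $e'=e_{p+1}$ from the sample. By \eqref{e:law} and \eqref{e:kappa}, $(1+o(1))\,p!\,\E\mathfrak J_p$ is at least
\[
\E\Big[\mathbf 1_{e_i\text{ distinct}}\,(a_{e_0}-a_{e_{p+1}})^2\,\frac{\eta}{r_{e_0}r_{e_{p+1}}}\,\big|\rho_0^{1/2}\kappa_0\,(\Delta M_{e_0e_{p+1}})\,\kappa_{p+1}\rho_{p+1}^{1/2}\big|^2\prod_{i=1}^p\frac\eta{w_i}\Big].
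\]
Expand the second formula of Lemma~\ref{lem:jump} into walks, as above. In probability,
\[
\sqrt{\frac{\eta}{r_{e_0}r_{e_{p+1}}}\prod_{i=1}^p\frac\eta{w_i}}\ \Delta M_{e_0e_{p+1}}=(-1)^p\sum_{i_1,\dots,i_p}\gamma_{0i_1}\kappa_{i_1}\gamma_{i_1i_2}\cdots\kappa_{i_p}\gamma_{i_p,p+1}+o(1),
\]
where the sum runs over the $p!$ orderings of $\{1,\dots,p\}$. In the limit array, these terms are again conditionally orthogonal. Fatou's lemma and \eqref{e:q} give
\begin{align*}
\liminf_{N\to\infty}\E\mathfrak J_p&\ge\E\Big[\big(a(x_0)-a(x_{p+1})\big)^2\,\big|h(x_0)^{1/2}g_{01}\cdots g_{p,p+1}h(x_{p+1})^{1/2}\big|^2\Big]\\
&=2\mathsf G_{ll}-2\,\E\langle ah,\cT^{p+1}(ah)\rangle_\cH ,
\end{align*}
where we used $\cT h=\cT^*h=h$ and $\tr h^2=1$. Together with \eqref{e:upper}, this shows that $\E\langle ah,\cA_\lambda(ah)\rangle_\cH\ge v_l$. Letting $\lambda\uparrow1$ gives \eqref{e:open}.

Finally, the vectors $a_lh\in\cH$ have Gram matrix $\mathsf G\le\id$, so $\sum_l\|P(a_lh)\|_\cH^2\le\rank P$. By \eqref{e:rank} and \eqref{e:open}, $\sum_lv_l\le D$. This proves Proposition~\ref{prop:main}, and hence Theorem~\ref{th:main}.\qed

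\section{Examples}\label{sec:exam}

\subsection{Cycles}
A Kirchhoff cycle with $N$ comparable, rationally independent lengths has $\cL/\Lm\to\infty$. Its wave numbers form a doubled arithmetic progression, so $\Sigma^2$ is bounded. The reflection condition in Hypothesis~\ref{hyp} therefore cannot be dropped.

\subsection{Graphs with several components}
Suppose that $\cQ$ has $J$ components of comparable lengths, and let $a_i$ be their normalized indicator functions. For eigenfunctions supported on single components, $\cV(a_i)=1$. The number variances of the components add up, since their phases are independent. If each component obeys \eqref{e:DM}, then \eqref{e:main} is asymptotically an equality. Thus the Bohigas-Giannoni-Schmit conjecture predicts that the constant in \eqref{e:main} is optimal for every $J$.

\subsection{Graphs with uniformly bounded data}
Take Kirchhoff graphs with $N$ edges, degrees at least $3$, and independent lengths drawn from a density on $[m,m']\subset(0,\infty)$. This includes complete graphs, as well as the regular graphs and lifts with random lengths of \cite[Section 8]{AISW}, with zero coupling constants. Hypothesis~\ref{hyp} holds almost surely, and $\cL/\Lm\ge Nm/m'$. Whatever the Benjamini-Schramm limit, the Weyl remainder has variance at least $(\pi^{-2}-o(1))\log N$. If equality holds asymptotically, the sequence is quantum ergodic. The lower bound persists with bounded edge potentials, which move $k_j$ by $O(1/k_j)$ and so do not change the variance.

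\appendix

\section{Properties of the Green's matrix}

In this appendix $\cL=1$, $0<\eta\Lm\le1$, $M=M(\theta+\ii\eta L)$ and $r_e=\tr\Im M_{ee}$. Implied constants are absolute.

\begin{lemma}\label{lem:ward}
\begin{enumerate}[\rm(i)]
\item The operator norm of $L^{1/2}ML^{1/2}$ is $O(1/\eta)$ and, as quadratic forms,
\[
\frac\eta2\Big(L_e\id+\sum_{e'}L_{e'}M_{ee'}M_{ee'}^*\Big)=\big(1+O(\eta^2\Lm^2)\big)\Im M_{ee}.
\]
\item We have $\Im\partial_eF=1-r_e/2$, where $\partial_e=\partial/\partial\theta_e$. In particular, the mean of $r_e$ over $\theta_e$ is $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The matrix $\ee^{\eta L/2}U\ee^{\eta L/2}$ is unitary, so $U^*\ee^{\eta L}U=\ee^{-\eta L}$. Multiply on the right by $\id-\ii M=2(\id-U)^{-1}$, and on the left by its adjoint. As $U(\id-\ii M)=-(\id+\ii M)$, we get
\[
\sinh(\eta L)+M^*\sinh(\eta L)M=-\ii\big(\cosh(\eta L)M-M^*\cosh(\eta L)\big).
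\]
The complex conjugate of the block $ee$ gives the formula. Multiplying instead by $L^{1/2}$ on both sides, we see that $x=\|L^{1/2}ML^{1/2}\|$ satisfies $\eta x^2\le2x\cosh1$.

(ii) We have $\partial_eF=-\ii\tr\big(U(\id-U)^{-1}\big)_{ee}=\ii-\frac12\tr M_{ee}$.
\end{proof}

Next we relate $M$ to the eigenfunctions. Write a solution of $-\psi''=k^2\psi$ on the bond $b$ as
\[
\psi_b(x)=u_b\,\ee^{-\ii k(x-L_b/2)}+u_{\hat b}\,\ee^{\ii k(x-L_b/2)},\qquad u=Y\phi .
\]
The vertex conditions are equivalent to $U(kL)\phi=\phi$. They imply $\|\psi'\|=k\|\psi\|$. Since $|\psi|^2+k^{-2}|\psi'|^2=2|\phi_e|^2$ on the edge $e$, we get $\|\psi\|^2=\phi^*L\phi$. If $\phi_j$ corresponds to $\psi_j$, the Riemann-Lebesgue lemma gives
\begin{equation}\label{e:RL}
\langle\psi_j,a\psi_j\rangle=\phi_j^*\mathsf A\phi_j+o(1)\quad(j\to\infty),\qquad\mathsf A=\operatorname{diag}(L_ea_e).
\end{equation}

For any $\theta$, the function $z\mapsto M(\theta+zL)$ is a meromorphic Herglotz function. It is bounded as $z\to\ii\infty$, and Hermitian on the real axis away from its poles. At a pole, the derivative of $U$ compressed to $\ker(\id-U)$ is the compression of $\ii L$. Hence
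\begin{equation}\label{e:poles}
\Im M\big(\theta+(k+\ii\eta)L\big)=\sum_j\frac{2\eta\,\phi_j\phi_j^*}{(k-k_j)^2+\eta^2}.
\end{equation}
Here the $k_j$ are all the real zeros of $\det(\id-U(\theta+kL))$, and the $\phi_j$ form $L$-orthonormal bases of the corresponding kernels.

\begin{lemma}\label{lem:QV}
For every observable $a$,
\[
\frac\eta4\sum_{e,e'}L_eL_{e'}(a_e-a_{e'})^2\,\E_\theta|M_{ee'}|^2\le2\sum_eL_ea_e^2-2\cV(a)+O(\eta\Lm\|a\|_\infty^2).
\]
In particular, $\cV(a)\le\|a\|_2^2$.
\end{lemma}

\begin{proof}
Expand the square. By Lemma~\ref{lem:ward}, the terms $a_e^2$ and $a_{e'}^2$ contribute at most $2\sum L_ea_e^2$, up to the stated error. It remains to bound the cross term.

The entries of $M$ have nonnegative frequencies, and $\E_\theta M=\ii\,\id$. So $\E_\theta M_{bb'}^2=-\delta_{bb'}$. Since $|z|^2=2(\Im z)^2+\Re z^2$,
\[
\sum_{e,e'}L_eL_{e'}a_ea_{e'}\,\E_\theta|M_{ee'}|^2=2\,\E_\theta\tr(\mathsf A\Im M\,\mathsf A\Im M)-\tr\mathsf A^2 .
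\]
Replace $\E_\theta$ by the average over $\theta=kL$, $k>0$, and insert \eqref{e:poles}. We obtain a double sum of nonnegative terms, of which we keep the diagonal ones. The $k_j$ have density $1/\pi$, and $\int\eta^2(x^2+\eta^2)^{-2}\dd x=\pi/2\eta$. By \eqref{e:RL}, the mean of the trace is at least $2\cV(a)/\eta$. As $\tr\mathsf A^2\le2\Lm\|a\|_\infty^2$, the inequality follows. For the last claim, let $\eta\to0$.
\end{proof}

The last lemma uses the spectral averaging argument of Combes, Germinet and Klein \cite{CGK}.

\begin{lemma}\label{lem:moments}
The count \eqref{e:count} satisfies $\E_\theta\,\mathfrak n^{p+1}\le R\,\E_\theta(\mathfrak n+4)^p$ for all $p\in\N$. Its moments are thus bounded in terms of $R$ alone.
\end{lemma}

\begin{proof}
Write $\mathfrak n=\sum_e\mathfrak n_e$, where $\mathfrak n_e$ is the mass of $(0,\pi R]$ under the measure $\sum_jL_e|(\phi_j)_e|^2\delta_{k_j}$. By \eqref{e:poles} and Lemma~\ref{lem:ward}(ii), the mean of this measure over $\theta_e$ is $L_e\,\dd k/\pi$. So the mean of $\mathfrak n_e$ over $\theta_e$ is $L_eR$. The same lemma shows that $\Im F$ oscillates by at most $2\pi$ as $\theta_e$ varies. By \eqref{e:count}, we get $\mathfrak n\le\mathfrak n'+4$, where $\mathfrak n'$ is the count after resampling $\theta_e$. Hence $\E[\mathfrak n_e\mathfrak n^p]\le L_eR\,\E(\mathfrak n'+4)^p$, and we sum over $e$.
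\end{proof}

\end{document}
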